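\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Monge--Amp\`ere equations with jumps]{Second-order regularity for
Monge--Amp\`ere equations with large jumps across an interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider strictly convex solutions of $\det D^2u=f$, where $f$ is positive,
is H\"older continuous on each side of a hypersurface, and jumps across it by an
arbitrary amount. In the plane, we prove that $u$ is $C^{1,1}$, and
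$C^{2,\beta}$ from each side, for every $C^{1,1}$ interface, and that this fails
for $C^{1,\sigma}$ interfaces for every $\sigma<1$. In all dimensions, the same
regularity holds if the interface is flat, or if the larger value of $f$ is taken
on a convex side. For a general Lipschitz interface, $u\in C^{1,\nu}$ with
$\nu>1/n$, whatever the size of the jump. The proofs combine tangential
differentiation, a maximum principle for transversal derivatives, and
perturbation.
\end{abstract}
\maketitle

\section{Introduction and problem setting}

Let $\Omega\subset\R^n$, $n\ge2$, be an open convex set, divided by a
hypersurface $\Gamma$ into two open sets $\Omega^+$ and $\Omega^-$. This paper
concerns the two-phase Monge--Amp\`ere equation
\begin{equation}\label{main}
\det D^2u=f\quad\text{in }\Omega,\qquad f=f_\pm\quad\text{in }\Omega^\pm .
\end{equation}
The function $f_\pm$ is continuous on $\Omega^\pm\cup\Gamma$, and for some
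constants $\lambda,\Lambda$,
\begin{equation}\label{bounds}
0<\lambda\le f\le\Lambda .
\end{equation}
The ratio $\Lambda/\lambda$ is arbitrary, and $f_+$ and $f_-$ are unrelated on
$\Gamma$. Solutions are understood in the sense of Alexandrov and are assumed to
be strictly convex. Strict convexity is automatic when $n=2$. When $n\ge3$ it is
needed even for $f=1$, by Pogorelov's example.

Our purpose is to decide whether the Schauder theory survives the jump, that is,
whether for H\"older continuous $f_\pm$ and a regular interface one has
\begin{equation}\label{goal}
u\in C^{1,1}_{\rm loc}(\Omega)\qquad\text{and}\qquad
D^2u\in C^{\beta}_{\rm loc}(\Omega^\pm\cup\Gamma).
\end{equation}
To our knowledge this has been open even when $f$ takes two constant values on
the two sides of a circle in $\R^2$, or of a plane in $\R^3$. We settle the
question in dimension two: \eqref{goal} holds for all $C^{1,1}$ interfaces, and
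no class $C^{1,\sigma}$ with $\sigma<1$ suffices. In higher dimensions we prove
\eqref{goal} for flat interfaces and for convex inclusions of higher density.
Precise statements are given in Theorems \ref{thm-main}--\ref{thm-ex}.

One motivation comes from optimal transport. If a piecewise smooth density is
transported onto a smooth density on a convex set, then the potential solves
\eqref{main}, and \eqref{goal} says that the optimal map is Lipschitz across the
discontinuity. Another comes from composite media. For uniformly elliptic linear
equations in divergence form with piecewise H\"older coefficients, piecewise
gradient estimates hold for any contrast and any $C^{1,\sigma}$ interface, even
when two interfaces touch \cite{LV,LN}. See \cite{KK,D} for coefficients which
are only measurable in one variable, and \cite{SS,E} for uniformly elliptic fully
nonlinear transmission problems. We shall see that \eqref{main} behaves
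differently: both the roughness and the touching of interfaces can produce
singularities.

We recall what is known for \eqref{main}. Caffarelli \cite{C1,C2,C3} proved that
$u\in C^{1,\theta}$ under \eqref{bounds}, that $u\in W^{2,p}$ for all finite $p$
if $f$ is continuous, and that $u\in C^{2,\alpha}$ if $f\in C^\alpha$. Under
\eqref{bounds} alone one also has $u\in W^{2,1+\epsilon}$ \cite{DF,DFS,Sch}. By
Wang's examples \cite{W}, $\theta$ and $\epsilon$ tend to zero as
$\Lambda/\lambda\to\infty$. We know of no better result for a large jump across a
curved interface. Across a straight line in the plane, the partial Legendre
transform makes the equation linear (compare \cite{Liu}), and we claim no novelty
in that case.

The boundary theory of optimal transport is also related, since there $f$ jumps
to zero. For convex domains we refer to \cite{CLW,SY,CT}, and for domains with
convex holes to \cite{AC,MR}.

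\section{Notation, definitions, and statements of main results}

We write $x=(x',x_n)$, and use subscripts for derivatives. A constant is
\emph{universal} if it depends only on $n,\lambda,\Lambda$. Unless stated
otherwise, $N$ denotes a universal constant which may vary between lines. All
right-hand sides satisfy \eqref{bounds}. If $\ell_z$ is the tangent plane of $u$
at $z$, we set
\[
S_h(z)=\{u<\ell_z+h\},\qquad S_h=S_h(0).
\]
When $u$ is smooth, $(u^{ij})$ is the inverse of $D^2u$, and
\[
L=u^{ij}\partial_{ij},\qquad \langle\xi,\zeta\rangle_u=u^{ij}\xi_i\zeta_j,\qquad
|\xi|_u^2=\langle\xi,\xi\rangle_u .
\]

\begin{definition}
The interface $\Gamma$ is Lipschitz, or of class $C^{1,\sigma}$, if near each of
its points there are orthonormal coordinates in which
$\Omega^\pm=\{\pm(x_n-\gamma(x'))>0\}$, with $\gamma$ in that class.
\end{definition}

\begin{definition}
A point $z\in\Gamma$ is \emph{$\beta$-regular} if, in some ball centered at $z$,
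$u$ is $C^{1,1}$ and $D^2u$ is $C^\beta$ up to $\Gamma$ from each side.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm-main}
Let $\alpha\in(0,1)$ and $\sigma\in(0,1]$. Let $u$ be a strictly convex solution
of \eqref{main}--\eqref{bounds}, where $f_\pm\in C^\alpha$ and
$\Gamma\in C^{1,\sigma}$, and let $z\in\Gamma$. Assume one of the following.
\begin{enumerate}
\item[(i)] $n=2$ and $\sigma>\sigma_0$, where
$\sigma_0=\sigma_0(\lambda,\Lambda)<1$. In particular, $\sigma=1$ is always
allowed.
\item[(ii)] $n\ge2$, $f_+(z)\ge f_-(z)$, and $\Omega^+\cap B_r(z)$ is convex for
some $r>0$.
\end{enumerate}
Then $z$ is $\beta$-regular with $\beta=\min\{\alpha,\sigma/n\}$.
\end{theorem}

As the labels $\pm$ may be exchanged, (ii) includes every flat interface. Part
(i) rests on the next theorem, which holds in all dimensions.

\begin{theorem}\label{thm-grad}
There is a universal $\nu>1/n$ with the following property. If $\Gamma$ is
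Lipschitz and $f_\pm$ are continuous, then every strictly convex solution of
\eqref{main}--\eqref{bounds} belongs to $C^{1,\nu}_{\rm loc}(\Omega)$.
\end{theorem}

In the plane, both theorems are sharp for large contrast.

\begin{theorem}\label{thm-ex}
For each $\sigma\in(0,1)$ there are positive constants $f_+<f_-$ and $c,c_\pm$,
and a strictly convex solution of \eqref{main} in $\R^2$ with
$\Omega^+=\{x_2>c|x_1|^{1+\sigma}\}$, such that
\[
u(0,x_2)=c_\pm|x_2|^{1+\frac1{1+\sigma}}\qquad\text{for }\pm x_2>0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $\rho_0,\rho_1$ be probability densities on bounded open sets
$\Omega,\Omega^*$, bounded between positive constants. Suppose that $\Omega^*$ is
convex, that $\rho_1$ is H\"older continuous, and that $\rho_0$ is H\"older
continuous on each side of $\Gamma$. Let $z\in\Gamma\cap\Omega$. Assume either
that $n=2$ and $\Gamma\in C^{1,1}$, or that $\Gamma\in C^{1,\sigma}$ and
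{\rm(ii)} holds with $\rho_0$ in place of $f$. Then near $z$ the optimal map for
the quadratic cost is Lipschitz, and its derivative is H\"older continuous up to
$\Gamma$ from each side.
\end{corollary}

The starting point is the scheme of Dong, Phan, and Sire \cite{DPS} for
degenerate quasilinear equations. When the coefficients depend only on $x_n$,
they estimate the tangential derivatives through the scalar linear equation which
these satisfy, recover the normal derivative from the equation itself, and then
perturb. We follow this scheme for flat interfaces, both for the nonlinear
equation (Lemma \ref{liouville}) and for its linearization (Lemma \ref{linear}).

The perturbation meets an obstacle which is absent for uniformly elliptic
equations. Blow-ups of \eqref{main} are affine, and under an eccentric affine
blow-up a smooth interface need not become flat. We therefore differentiate the
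equation \emph{across} the interface as well. In such a direction $e$, the frozen
right-hand side is monotone, so $u_e$ is a subsolution of the linearized
equation. This gives the bound $(u_e)_+^{n+1}\le Nu$, and a Harnack argument
improves the exponent (Lemma \ref{transversal}). In the plane, the improved
exponent is just enough to flatten a $C^{1,1}$ curve.

Several other ideas are borrowed. The computation in Lemma \ref{radial} adapts
the monotonicity formula of Collins and Tong \cite{CT}. Second differences are
used as by Caffarelli and Li \cite{CL}, and Lemma \ref{improve} follows the small
perturbation method of Savin \cite{S2}. Monotonicity of a coefficient in one
direction was exploited in linear problems by Savar\'e \cite{Sav}, and the
exponent $1/n$ is familiar from the obstacle problem \cite{S1}.

We use the following facts about strictly convex solutions, for which we refer to
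\cite{F,G} unless another source is given.

\smallskip\noindent
{\bf(P1)} If $S_h(z)\Subset\Omega$, there is a linear map $T$ with
$|\det T|=h^{n/2}$ such that $\tilde u(x)=h^{-1}(u-\ell_z)(z+Tx)$ satisfies
$B_{1/N}\subset\{\tilde u<1\}\subset B_N$. We call $\tilde u$ \emph{normalized}.
It solves the equation with right-hand side $f(z+Tx)$. After composing with an
orthogonal map, we may assume that $T$ preserves $\{x_n>0\}$.

\smallskip\noindent
{\bf(P2)} Let $u$ be normalized with $S_k\Subset\Omega$, $k\in\{2,4\}$. There are
universal $\theta,K>0$ such that $\|u\|_{C^{1,\theta}(S_{k-1/2})}\le N$ and, for
$y\in S_1$ and $t\le1/N$,
\[
B_{t/N}(y)\subset S_t(y)\subset B_{Nt^\theta}(y),\qquad
S_t(y)\subset S_{Kt}(y')\quad\text{for all }y'\in S_t(y).
\]
If $f\in C^\alpha$, then $u$ satisfies interior $C^{2,\alpha}$ estimates, and if
$f$ is smooth, then so is $u$.

\smallskip\noindent
{\bf(P3)} If $u,v\in C(\overline U)$ are convex solutions with right-hand sides
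$f,g$ in a bounded convex set $U$, then
\[
\sup_U|u-v|\le\sup_{\partial U}|u-v|
+N\operatorname{diam}(U)\,\|f-g\|_{L_n(U)} .
\]
This follows by comparing $v$ with $u+\phi$, and $u$ with $v+\phi$, where
$\det D^2\phi=|f^{1/n}-g^{1/n}|^n$ and $\phi=0$ on $\partial U$, and applying
Alexandrov's estimate to $\phi$.

\smallskip\noindent
{\bf(P4)} (Weak Harnack inequality \cite{CG,LMT}.) There is a universal $q>0$
such that, if $u,w$ are smooth, $S_{4h}(y)\Subset\Omega$, and $w\ge0$, $Lw\le0$
in $S_{2h}(y)$, then
\[
\Big(\fint_{S_h(y)}w^q\Big)^{1/q}\le N\inf_{S_h(y)}w .
\]

\smallskip\noindent
{\bf(P5)} (Pogorelov's estimate.) If $u$ is smooth and normalized,
$S_2\Subset\Omega$, and $f_e=0$ for a unit vector $e$, then $(1-u)u_{ee}\le N$ in
$S_1$. The classical proof differentiates the equation only in the direction $e$.

\smallskip
Solving the Dirichlet problem in $S_4$, using (P2) and (P3), and subtracting a
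tangent plane, we obtain the following approximation.

\begin{lemma}\label{approx}
For every $\epsilon>0$ there is $\delta=\delta(\epsilon,n,\lambda,\Lambda)>0$
with the following property. Let $u$ be normalized with $S_4\Subset\Omega$, and
let $g$ be smooth with $\|f-g\|_{L_n(S_4)}\le\delta$. Then there is a smooth
convex $v$ in $S_4$ such that
\[
\det D^2v=g,\qquad v(0)=0,\qquad\nabla v(0)=0,\qquad
\|u-v\|_{C^1(S_3)}\le\epsilon .
\]
\end{lemma}

Note that in this lemma
$S_{t-\epsilon}\subset\{v<t\}\subset S_{t+\epsilon}$ for $t\le2$ and small
$\epsilon$, so the sections of $v$ are close to those of $u$.

Section \ref{sec-flat} treats flat interfaces. Section \ref{sec-shape} controls
the shape of the sections near a curved interface. The theorems are proved in
Section \ref{sec-curved}.

\section{Second-order estimates for equations with flat interfaces}
\label{sec-flat}

In this section $\bar f=f_\pm$ on $\{\pm x_n>0\}$, where
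$f_\pm\in[\lambda,\Lambda]$ are constants. Let $\cG$ be the group of linear maps
which preserve $\{x_n>0\}$ and have determinant $\pm1$. The function
\[
P_0(x)=\tfrac12\big(|x'|^2+\bar f\,x_n^2\big)
\]
solves $\det D^2P_0=\bar f$. The solutions $P_0\circ A$, $A\in\cG$, are exactly
the functions
\begin{equation}\label{model}
\tfrac12x'\cdot Bx'+x_n\,b\cdot x'
+\tfrac12\Big(b\cdot B^{-1}b+\frac{\bar f}{\det B}\Big)x_n^2,
\qquad B>0,\quad b\in\R^{n-1}.
\end{equation}
One may take $Ax=(B^{1/2}x'+x_nB^{-1/2}b,\ x_n/\sqrt{\det B})$. The two main
results of the section say that every solution is close to one of these models at
some scale, and that closeness persists at all smaller scales.

\begin{proposition}\label{close}
Let $u$ be a strictly convex solution of $\det D^2u=\bar f$ near the origin, with
$u(0)=0$ and $\nabla u(0)=0$. For every $\epsilon>0$ there are $r>0$ and
$A\in\cG$ such that $rA\overline{B_3}$ lies in the domain of $u$ and
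$|r^{-2}u(rAx)-P_0(x)|\le\epsilon$ in $B_3$.
\end{proposition}

\begin{proposition}\label{expand}
Let $\beta\in(0,1/2]$. There are $\epsilon_0,\eta_0>0$, depending only on
$\beta,n,\lambda,\Lambda$, such that the following holds. Suppose that
$\det D^2u=f$ in $B_2$, that $|u-P_0|\le\epsilon_0$ in $B_1$, and that
\begin{equation}\label{data}
\Big(\fint_{B_r}|f-\bar f|^n\Big)^{1/n}\le\eta_0r^\beta\qquad
\text{for all }r\le2 .
\end{equation}
Then there are an affine function $\ell$ and $A\in\cG$, with $|A-I|\le1/2$, such
that $|u-\ell-P_0\circ A|\le|x|^{2+\beta}$ in $B_{1/2}$.
\end{proposition}

We begin with a lemma which will also serve for curved interfaces. If $u(0)=0$
and $\nabla u(0)=0$, we set
\[
J=x\cdot\nabla u-2u,\qquad \omega(h)=h^{-1}\sup_{S_h}|J| .
\]
The quantity $\omega$ is invariant under normalization.

\begin{lemma}\label{radial}
Let $u$ be smooth, with $u(0)=0$, $\nabla u(0)=0$, $S_2\Subset\Omega$, and
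$x\cdot\nabla f\le0$. Then, for a universal $m>1$,
\begin{equation}\label{dini}
\int_0^1\omega(h)^m\,\frac{dh}h\le N .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi=x\cdot\nabla u$. By convexity, (P1), and (P2), we have
$u\le\psi\le Nu$ in $S_1$, and $\omega\le N$ on $(0,1]$. The matrix
$U^{ij}=fu^{ij}$ is divergence free. Since $\nabla\psi=D^2u\,x+\nabla u$ and
$\nabla J=D^2u\,x-\nabla u$,
\[
U^{ij}\psi_{ij}=2nf+x\cdot\nabla f\le2nf,\qquad
|\nabla\psi|_u^2=4\psi+|\nabla J|_u^2 .
\]
For $a\in(0,1)$, multiply the first relation by $(\max\{\psi,a\}^{-n/2}-1)_+$ and
integrate by parts in $S_1$. This gives
\[
\frac n2\int_{\{a<\psi<1\}}\psi^{-\frac n2-1}\big(4\psi+|\nabla J|_u^2\big)f
\le2n\int_{\{a<\psi<1\}}\psi^{-\frac n2}f
+2n\,a^{-\frac n2}\int_{\{\psi\le a\}}f .
\]
The integrals of $\psi^{-n/2}f$ cancel, and the last term is at most
$Na^{-n/2}|S_a|\le N$. Letting $a\to0$, we find
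$\int_{S_{h_0}}u^{-n/2-1}|\nabla J|_u^2\le N$ for a universal $h_0$. By Fubini's
theorem,
\[
\int_0^{h_0}E(h)\,\frac{dh}h\le N,\qquad\text{where }
E(h)=h^{-\frac n2-1}\int_{S_h}|\nabla J|_u^2 .
\]
It remains to show that $\omega(h)^m\le NE(h)$. Both sides are invariant under
normalization, so we take $h=1$ and $u$ normalized. Then
\[
\int_{S_1}|\nabla J|\le E(1)^{1/2}\Big(\int_{S_1}\Delta u\Big)^{1/2}
\le NE(1)^{1/2}.
\]
Also $J(0)=0$ and $\|J\|_{C^\theta(S_1)}\le N$. The Poincar\'e inequality now
gives $\omega(1)^{1+n/\theta}\le NE(1)^{1/2}$.
\end{proof}

The lemma applies after mollification to right-hand sides of the form
\begin{equation}\label{convex-type}
a+b\chi_D,\qquad b\ge0,\quad D\text{ convex},\quad 0\in\overline D .
\end{equation}
Indeed, replace $\chi_D$ by $\chi_{D+B_{2\epsilon}}*\phi_\epsilon$, where
$\phi_\epsilon\ge0$ is a mollifier supported in $B_\epsilon$. This is an average
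of indicator functions of convex sets containing the origin, so it is
nonincreasing along rays. It converges to $\chi_D$ in $L_{n,\rm loc}$.

\begin{lemma}\label{liouville}
Let $u$ be a convex solution of $\det D^2u=\bar f$ in $\R^n$ which is homogeneous
of degree two and positive outside the origin. Then $u=P_0\circ A$ for some
$A\in\cG$.
\end{lemma}

\begin{proof}
We may assume that $u$ is normalized. By Lemma \ref{approx}, $u$ is a limit of
smooth solutions $v$ whose right-hand sides depend only on $x_n$. Fix a unit
vector $e\perp e_n$. Applying (P5) to $v$ and using homogeneity, we see that
$M:=\operatorname{ess\,sup}_{\R^n}u_{ee}$ is finite. Set
\[
\Delta_su(x)=s^{-2}\big(u(x+se)+u(x-se)-2u(x)\big).
\]
Then $\Delta_su\le M$, and $\Delta_su\to u_{ee}$ in $L_{1,\rm loc}$ as $s\to0$.
By homogeneity, $M$ is also the essential supremum over $S_{1/2}$, so
$\sup_{S_{1/2}}\Delta_su\to M$.

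The functions $v(\cdot\pm se)$ solve the same equation as $v$. The concavity of
$\log\det$ therefore gives $v^{ij}(\Delta_sv)_{ij}\ge0$. We apply (P4) to
$M+o(1)-\Delta_sv$, and let $v\to u$ with $s$ fixed, to get
\[
\Big(\fint_{S_{1/2}}(M-\Delta_su)^q\Big)^{1/q}
\le N\inf_{S_{1/2}}(M-\Delta_su).
\]
Letting $s\to0$ shows that $u_{ee}=M$ a.e.

As $e$ was arbitrary, $u=\frac12x'\cdot Bx'+b(x_n)\cdot x'+c(x_n)$ with a
constant matrix $B>0$. Since $u$ is convex in $x_n$ for every $x'$, the function
$b$ is affine, and by homogeneity it is linear. The equation then determines
$c''$, and $u$ has the form \eqref{model}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{close}]
After rescaling, $u$ is normalized and $S_4$ is compactly contained in its
domain. The function $\bar f$ has the form \eqref{convex-type}, with $D$ one of
the two half spaces. By Lemmas \ref{approx} and \ref{radial} and Fatou's lemma,
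$u$ satisfies \eqref{dini}. Hence $\omega(h_k)\to0$ along some sequence
$h_k\to0$.

Normalize $u$ at the heights $h_k$ by maps preserving $\{x_n>0\}$. By (P2), a
subsequence converges in $C^1$ to a solution $u_*$ with
$x\cdot\nabla u_*=2u_*$ in $\{u_*<1\}$. The homogeneous extension of $u_*$
satisfies the hypotheses of Lemma \ref{liouville}. Thus $u_*=P_0\circ A_*$ near
the origin, with $A_*\in\cG$. The assertion follows on taking $k$ large and
composing with $A_*^{-1}$ and a dilation.
\end{proof}

We turn to Proposition \ref{expand}. The linearization of the equation at $P_0$
is $\bar f\Delta'w+w_{nn}=0$, where $\Delta'$ is the Laplacian in $x'$. It can be
written as
\begin{equation}\label{lin}
\operatorname{div}\big(\bar f\,\nabla_{x'}w,\ w_n\big)=0 .
\end{equation}

\begin{lemma}\label{linear}
Let $w$ be a weak solution of \eqref{lin} in $B_{1/2}$ with $|w|\le1$. Then $w$
is $C^{1,1}$ on compact subsets, with uniform bounds. Moreover, there are an
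affine function $\ell$, a symmetric matrix $B$, and a vector $b$, all universally
bounded, such that in $B_{1/4}$,
\[
\Big|w-\ell-\tfrac12x'\cdot Bx'-x_n\,b\cdot x'
+\tfrac12(\operatorname{tr}B)\,\bar f\,x_n^2\Big|\le N|x|^3 .
\]
\end{lemma}

\begin{proof}
Every tangential derivative $W=\nabla_{x'}^kw$ solves \eqref{lin}. It is locally
bounded, by difference quotients, the Caccioppoli inequality, and Moser's
estimate. The equation gives $W_{nn}=-\bar f\Delta'W$, so $W_{nn}$ is locally
bounded, and by interpolation so is $W_n$. In particular $w$ is locally
$C^{1,1}$. The expansion follows from Taylor's formula applied to the smooth
functions $w(\cdot,0)$ and $w_n(\cdot,0)$ in the identity
\[
w(x)=w(x',0)+x_nw_n(x',0)-\bar f\int_0^{x_n}(x_n-s)\,\Delta'w(x',s)\,ds .
\qedhere
\]
\end{proof}

\begin{lemma}\label{improve}
There are universal $\rho,\epsilon_1,\eta_1>0$ with the following property. Let
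$u\in C(\overline{B_1})$ solve $\det D^2u=f$, and suppose that
\[
\sup_{B_1}|u-P_0|\le\epsilon\le\epsilon_1,\qquad
\|f-\bar f\|_{L_n(B_1)}\le\eta_1\epsilon .
\]
Then $|u-\ell-P_0\circ A|\le\epsilon\rho^{5/2}$ in $B_{2\rho}$, for some affine
$\ell$ and some $A\in\cG$ with $|A-I|\le N\epsilon$.
\end{lemma}

\begin{proof}
The number $\rho$ is fixed at the end. Suppose that the assertion fails for a
sequence $u_k$ with $\epsilon_k\to0$ and
$\|f_k-\bar f_k\|_{L_n(B_1)}=o(\epsilon_k)$. We omit the index $k$ from $\bar f$
and $P_0$, and set $w_k=(u_k-P_0)/\epsilon_k$.

\smallskip\noindent
{\em Step 1: compactness.} Choose a smooth $g=g(x_n)$ with
$\|g-\bar f\|_{L_n(B_1)}=o(\epsilon_k)$. Let $Q=\frac12|x'|^2+G(x_n)$, where
$G''=g$ and $G(0)=G'(0)=0$. Let $v$ solve $\det D^2v=g$ in $B_1$ with $v=u_k$ on
$\partial B_1$. By (P3), $W=(v-Q)/\epsilon_k$ differs from $w_k$ by $o(1)$.

Since $|v-Q|\le2\epsilon_k$, the sections of $v$ and of $Q$ at points of
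$B_{3/4}$ and of height $r^2$ are comparable to balls of radius $r$, whenever
$N\sqrt{\epsilon_k}\le r\le1/N$. In particular they are compactly contained in
$B_1$, so $v$ is strictly convex \cite{C1} and smooth there. The concavity of
$\log\det$ gives
\[
v^{ij}W_{ij}\le0\le Q^{ij}W_{ij}.
\]
Let $m_1\le W\le m_2$ in $B_{N_1r}(y)$, with $N_1$ large and universal. One of
$W-m_1$ and $m_2-W$ is at least $(m_2-m_1)/2$ on half of $B_r(y)$. We apply (P4)
to that function, relative to $v$ in the first case and to $Q$ in the second.
This yields
\[
\operatorname{osc}_{B_r(y)}W\le(1-1/N)\operatorname{osc}_{B_{N_1r}(y)}W
\]
for all $r$ in the above range. Hence a subsequence of $w_k$ converges uniformly
on $\overline{B_{1/2}}$ to a continuous function $w$ with $|w|\le1$.

\smallskip\noindent
{\em Step 2: comparison.} Let $\bar w_k$ solve \eqref{lin} in $B_{1/2}$ with
boundary values $w$. These functions are equicontinuous on $\overline{B_{1/2}}$.
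Fix $s<1/2$. By Lemma \ref{linear}, for large $k$ the function
$P_0+\epsilon_k\bar w_k$ is convex and $C^{1,1}$ in $B_s$, and its Hessian
determinant is $\bar f+O_s(\epsilon_k^2)$. By (P3),
\[
\sup_{B_s}|w_k-\bar w_k|\le\sup_{\partial B_s}|w_k-\bar w_k|+o(1).
\]
Letting $k\to\infty$ and then $s\to1/2$, we obtain
$\sup_{B_{1/4}}|w_k-\bar w_k|\to0$.

Let $\ell,B,b$ be given by Lemma \ref{linear} for $\bar w_k$. Let $P_0\circ A$ be
the function \eqref{model} with parameters $I+\epsilon_kB$ and $\epsilon_kb$.
Then $|A-I|\le N\epsilon_k$, and
\[
|u_k-\epsilon_k\ell-P_0\circ A|\le\epsilon_k\big(N\rho^3+o(1)\big)
\quad\text{in }B_{2\rho}.
\]
If $\rho\le1/8$ is chosen with $N\rho^3\le\frac12\rho^{5/2}$, this is a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{expand}]
Put $u_0=u$ and $\delta_j=\epsilon_0\rho^{j\beta}$. We show inductively that
Lemma \ref{improve} applies to $u_j$ with $\epsilon=\delta_j$. Given the
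resulting $\ell_j$ and $A_j$, we set
\[
u_{j+1}(x)=\rho^{-2}(u_j-\ell_j)(\rho A_j^{-1}x).
\]
Then $|u_{j+1}-P_0|\le\delta_j\rho^{1/2}\le\delta_{j+1}$ in $B_1$.

The right-hand side of $u_j$ is $f(\rho^jT_jx)$, where
$T_j=A_0^{-1}\cdots A_{j-1}^{-1}\in\cG$. If $\epsilon_0$ is small, then
$|T_j-I|\le N\sum_i\delta_i\le1/4$. As $\bar f$ is invariant under $\rho^jT_j$,
\eqref{data} bounds the $L_n(B_1)$ distance from this right-hand side to $\bar f$
by $N\eta_0\rho^{j\beta}$. This is at most $\eta_1\delta_j$ if $\eta_0$ is small,
and the induction is complete.

Scaling back, $u$ is within $\delta_j\rho^{2j}$ of $P_0\circ T_j^{-1}$ plus an
affine function in $B_{\rho^j/2}$. These approximations converge geometrically,
and their limit has the required property if $\epsilon_0$ is small.
\end{proof}

\section{Estimates for sections near curved interfaces}\label{sec-shape}

This section contains two estimates which restrict the eccentricity of small
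sections. For a vector $e$, let
\[
M(h)=\sup_{S_h(z)}\big(u_e-u_e(z)\big).
\]

\begin{proposition}\label{monotone}
There are universal $\delta>0$ and $\mu\in(\frac1{n+1},\frac12)$ such that the
following holds. Suppose that $S_{4h}(z)\Subset\Omega$ and $|f-\bar f|\le\delta$
in $S_{4h}(z)$, where $\bar f:\R^n\to[\lambda,\Lambda]$ is nondecreasing in the
direction $e$. Then $M(h/2)\le2^{-\mu}M(h)$.
\end{proposition}

\begin{proposition}\label{round}
For each $\epsilon>0$ there are $t\in(0,1)$ and $\delta>0$, depending only on
$\epsilon,n,\lambda,\Lambda$, such that the following holds. Suppose that
$S_{4h}\Subset\Omega$ and $|f-\bar f|\le\delta$ in $S_{4h}$, where $\bar f$ has
the form \eqref{convex-type}. Then
\[
t^{\frac12+\epsilon}S_h\subset S_{th}\subset t^{\frac12-\epsilon}S_h .
\]
\end{proposition}

The first proposition depends on the following lemma, in which $z=0$.

\begin{lemma}\label{transversal}
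Let $u$ be smooth, with $u(0)=0$, $\nabla u(0)=0$, $S_2\Subset\Omega$, and
$f_e\ge0$. Then, for a universal $\eta>0$,
\[
M(1/2)^{n+1}\le\frac{1-\eta}2\,M(1)^{n+1}.
\]
\end{lemma}

\begin{proof}
We normalize $u$, and multiply $e$ by a constant so that $M(1)=1$. If
$se\in\partial S_1$ with $s>0$, then $1\le sM(1)$, and so $|e|\le N$. Set
$p=u_e$. Then
\begin{equation}\label{ident}
Lu=n,\qquad Lp=f_e/f\ge0,\qquad |\nabla p|_u^2=u_{ee},\qquad
\langle\nabla u,\nabla p\rangle_u=p .
\end{equation}

\smallskip\noindent
{\em Step 1: $p_+^{n+1}\le u$ in $S_1$.} Let $m>n+1$. The function $p_+^m-u$ is
nonpositive on $\partial S_1$. Suppose that it has a positive maximum in $S_1$.
At that point $p>0$, and the vanishing of the derivative in the direction $e$
gives $mp^{m-1}u_{ee}=p$. By \eqref{ident},
\[
L(p^m-u)\ge m(m-1)p^{m-2}u_{ee}-n=m-1-n>0,
\]
which is impossible. Now let $m\downarrow n+1$.

\smallskip\noindent
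{\em Step 2: a differential inequality.} Let
\[
k=\frac{n+2}2,\qquad\kappa=\frac k{n+1}\in(0,1),\qquad G=u^\kappa-p_+^k .
\]
By Step 1, $G\ge0$ in $S_1$. The exponents are chosen so that
\[
\kappa(1-\kappa)k(k-1)=\kappa^2(n+1-k)(k-1)=\kappa^2n^2/4 .
\]
Where $p>0$, \eqref{ident} gives $|\nabla u|_u|\nabla p|_u\ge p$. Hence, by the
inequality of arithmetic and geometric means,
\begin{align}
LG&\le n\kappa u^{\kappa-1}-\kappa(1-\kappa)u^{\kappa-2}|\nabla u|_u^2
-k(k-1)p^{k-2}|\nabla p|_u^2\notag\\
&\le n\kappa\,u^{\frac\kappa2-1}\big(u^{\frac\kappa2}-p^{\frac k2}\big)
\le\frac{nG}u .\label{LG}
\end{align}

\smallskip\noindent
{\em Step 3: $G\ge1/N$ on $\partial S_{1/2}$.} Let $K$ be as in (P2). Take $t$ so
small that $1/4<u<3/4$ in $S_{4Kt}(y)$ for every $y\in\partial S_{1/2}$. We claim
that, for suitable universal $t$ and $c\in(0,1)$,
\begin{equation}\label{spread}
G\ge\epsilon\ \text{ in }S_t(y)\quad\Longrightarrow\quad
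G\ge c\,\epsilon\ \text{ in }S_t(y')
\end{equation}
whenever $\epsilon\le1/8$, $y,y'\in\partial S_{1/2}$, and $y'\in S_t(y)$.

Fix a smooth, concave, nondecreasing function $\chi$ on $[0,\infty)$ which equals
$s$ on $[0,1/2]$ and is constant on $[1,\infty)$. In $S_{2Kt}(y')$, define
\[
w=\chi(G/\epsilon)+4\,(2Kt-u+\ell_{y'})\ge0 .
\]
On the set $\{G\le\epsilon\}$ we have $p>0$, so $w$ is smooth. By \eqref{LG},
$L\chi(G/\epsilon)\le4n$, and therefore $Lw\le0$. Moreover, $w\ge1/2$ on
$S_t(y)$, which by (P1) and (P2) fills a universal fraction of $S_{Kt}(y')$. Thus
(P4) gives $w\ge2c$ in $S_{Kt}(y')$, with $c>0$ independent of $t$. If
$8Kt\le c$, it follows that $G/\epsilon\ge\chi(G/\epsilon)\ge c$ there. This
proves \eqref{spread}.

At the point $y_0\in\partial S_{1/2}$ on the ray spanned by $-e$, we have $p\le0$
and $G=2^{-\kappa}$. By the $C^{1,\theta}$ bound, $G\ge1/8$ in $S_t(y_0)$, after
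decreasing $t$ if necessary. The set $\partial S_{1/2}$ is connected and
contained in $B_N$, and $B_{t/N}(y)\subset S_t(y)$. A universal number of
applications of \eqref{spread} therefore completes Step 3.

\smallskip
Since $p$ is nondecreasing in the direction $e$, its maximum over
$\overline{S_{1/2}}$ is attained on the boundary. Hence
$M(1/2)^k\le2^{-\kappa}-1/N$. Raising this to the power $1/\kappa$ gives the
lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{monotone}]
The statement is affine invariant. We may thus assume that $h=1$, $z=0$, $u$ is
normalized, and $|e|=1$. Then $M(1)\ge1/N$. Mollifications of $\bar f$ are
nondecreasing in the direction $e$. We apply Lemma \ref{transversal} to the
corresponding function $v$ of Lemma \ref{approx}. If $\delta$ is small, the
$C^1$ closeness of $v$ to $u$ and (P2) give
\[
M(1/2)^{n+1}\le\tfrac12(1-\eta/2)\,M(1)^{n+1}.
\]
This is the assertion for some $\mu>1/(n+1)$, which we decrease if needed so that
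$\mu<1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{round}]
Again let $h=1$ and let $u$ be normalized. Let $v$ be as in Lemma \ref{approx},
with $g$ the mollification of $\bar f$ described after \eqref{convex-type}. For a
unit vector $\xi$, define $d(s)>0$ by $v(d(s)\xi)=s$. At the point $d(s)\xi$ we
have $x\cdot\nabla v\ge v$, and so
\[
\Big|\frac{s\,d'(s)}{d(s)}-\frac12\Big|
=\Big|\frac v{x\cdot\nabla v}-\frac12\Big|\le\omega(s),
\]
where $\omega$ refers to $v$. By \eqref{dini} and H\"older's inequality,
\[
\Big|\log\frac{d(t)}{d(1)}-\frac12\log t\Big|\le N|\log t|^{1-1/m}.
\]
Choose $t$ so that the right-hand side is at most $\frac\epsilon2|\log t|$. Then
choose $\delta$ so small that passing from the sections of $v$ to those of $u$
changes the left-hand side by at most the same amount.
\end{proof}

\section{Regularity across curved interfaces}\label{sec-curved}

For a point $z$, let $r(h)$ and $R(h)$ be the radii of the largest ball contained
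in $S_h(z)$ and of the smallest ball containing it, both centered at $z$. By
strict convexity, $R(h)\to0$ as $h\to0$, locally uniformly in $z$.

\subsection{H\"older estimates for the gradient}

\begin{proof}[Proof of Theorem \ref{thm-grad}]
Let $z_0\in\Gamma$. Extend the local graph function $\gamma$ to a Lipschitz
function on $\R^{n-1}$, and let $\bar f=f_\pm(z_0)$ on the two sides of its
graph. Then $\bar f$ is nondecreasing in every direction of an open cone around
$e_n$ or $-e_n$, and $|f-\bar f|\le\delta$ near $z_0$. If $z_0\notin\Gamma$, we
take $\bar f=f(z_0)$ instead. In the rest of this proof, $N$ may depend on $u$,
$f$, and $\Gamma$.

Fix $n$ independent unit vectors in the cone, and let $e$ be one of them.
Iterating Proposition \ref{monotone}, we get $M(h)\le Nh^\mu$ for all $z$ near
$z_0$ and all small $h$. If $z+se\in\partial S_h(z)$ with $s>0$, then
$h\le sM(h)$, so that $s\ge h^{1-\mu}/N$. By (P1), $S_h(z)$ also contains
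$z-se/N$. Taking the convex hull over the $n$ directions, we find
\begin{equation}\label{inner}
r(h)\ge h^{1-\mu}/N .
\end{equation}
Consequently,
\[
0\le u(x)-\ell_z(x)\le N|x-z|^{1+\nu},\qquad \nu=\frac\mu{1-\mu}>\frac1n,
\]
for all $x,z$ near $z_0$. This implies that $u\in C^{1,\nu}$ near $z_0$.
\end{proof}

\subsection{Local second-order estimates}

The next proposition identifies the information about the sections which is
needed for the perturbation argument.

\begin{proposition}\label{criterion}
Let $f_\pm\in C^\alpha$, $\Gamma\in C^{1,\sigma}$, and $z\in\Gamma$. If
\begin{equation}\label{ecc}
\liminf_{h\to0}\frac{R(h)^{1+\sigma}}{r(h)}=0,
\end{equation}
then $z$ is $\beta$-regular with $\beta=\min\{\alpha,\sigma/n\}$.
\end{proposition}

\begin{proof}
We may assume that $z=0$, $\ell_z=0$, $\gamma(0)=0$, and $\nabla\gamma(0)=0$. Let
$\bar f=f_\pm(0)$ on $\{\pm x_n>0\}$.

\smallskip\noindent
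{\em Step 1: blow-up.} Let $h_j\to0$ realize \eqref{ecc}. Let
$u_j=h_j^{-1}u\circ T_j$ be normalized, with $T_j$ preserving $\{x_n>0\}$. Then
$(T_jx)_n=\tau_jx_n$, and by (P1),
\[
\tau_j\ge r(h_j)/N,\qquad |T_j|\le NR(h_j).
\]
The interface for $u_j$ is $\{x_n=\gamma_j(x)\}$, where
$\gamma_j(x)=\tau_j^{-1}\gamma((T_jx)')$. The function $\gamma_j$ vanishes at the
origin together with its gradient, and
\[
[\nabla\gamma_j]_{C^\sigma}
\le[\nabla\gamma]_{C^\sigma}\,\frac{|T_j|^{1+\sigma}}{\tau_j}\to0 .
\]
So these interfaces converge to $\{x_n=0\}$ in $C^{1,\sigma}$ on bounded sets.
Since $|T_j|\to0$, the $C^\alpha$ seminorms of $f_\pm\circ T_j$ also tend to
zero. By (P2), a subsequence of $u_j$ converges near the origin to a strictly
convex solution of $\det D^2u_\infty=\bar f$.

We apply Proposition \ref{close} to $u_\infty$ with $\epsilon=\epsilon_0/4$, and
perform the resulting fixed change of variables on $u_j$. For large $j$, we
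obtain an affine rescaling of $u$, again called $u$, with
$|u-P_0|\le\epsilon_0/2$ in $B_3$. Its interface, again called $\Gamma$, is as
close as we wish to $\{x_n=0\}$ in $C^{1,\sigma}$, and its right-hand sides
$f_\pm$ are as close as we wish to $f_\pm(0)$ in $C^\alpha$.

\smallskip\noindent
{\em Step 2: expansions on $\Gamma$.} Let $y\in\Gamma$ be close to $0$. Move $y$
to the origin, make the tangent plane horizontal by a small rotation, and
subtract an affine function from $u$. Let $\bar f_y$ be the flat two-valued
function with values $f_\pm(y)$. The new solution is within $\epsilon_0$ of the
corresponding $P_0$ in $B_1$. The interface differs from its tangent plane on a
fraction $o(1)r^\sigma$ of $B_r$, so
\[
\Big(\fint_{B_r}|f-\bar f_y|^n\Big)^{1/n}\le o(1)\,\big(r^\alpha+r^{\sigma/n}\big),
\qquad r\le2,
\]
where $o(1)\to0$ as $j\to\infty$. For large $j$, Proposition \ref{expand}
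applies. Thus there is a function $P_y$ such that
\begin{equation}\label{taylor}
|u(x)-P_y(x)|\le|x-y|^{2+\beta}\qquad\text{in }B_{1/2}(y).
\end{equation}
On each side of the tangent plane at $y$, $P_y$ is a quadratic polynomial whose
Hessian has determinant $f_\pm(y)$ and lies between $I/N$ and $NI$.

\smallskip\noindent
{\em Step 3: estimates away from $\Gamma$.} Here $N$ may also depend on $\alpha$
and $\sigma$. Let $x\notin\Gamma$ be close to $0$, let $y$ be a nearest point of
$\Gamma$, and let $d=|x-y|$. The ball $B_d(x)$ lies on one side of $\Gamma$, and
on the same side of the tangent plane at $y$. Set
\[
v(\xi)=d^{-2}u(x+d\xi),\qquad Q(\xi)=d^{-2}P_y(x+d\xi).
\]
Then $Q$ is a uniformly convex quadratic polynomial in $B_1$, and
$|v-Q|\le Nd^\beta$ by \eqref{taylor}. For small $d$, the interior
$C^{2,\alpha}$ estimate in (P2) gives $\|D^2v\|_{C^\alpha(B_{3/4})}\le N$.

Hence $v-Q$ solves a uniformly elliptic linear equation with the $C^\alpha$
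coefficients $\int_0^1\operatorname{cof}(sD^2v+(1-s)D^2Q)\,ds$. Its right-hand
side is $f_\pm(x+d\,\cdot)-f_\pm(y)$, whose $C^\alpha$ norm is at most
$Nd^\alpha$. The Schauder estimate yields
$\|v-Q\|_{C^{2,\alpha}(B_{1/2})}\le Nd^\beta$. Scaling back,
\[
|D^2u(x)|+[D^2u]_{C^\beta(B_{d/2}(x))}\le N .
\]
Each side of $\Gamma$ is a Lipschitz domain. Summing along chains of such balls,
we conclude that $D^2u$ is $C^\beta$ up to $\Gamma$ from each side. As
$u\in C^1$, it is also $C^{1,1}$ across $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
It suffices to verify \eqref{ecc}. The constants $N$ below may depend on $u$,
$f$, and $\Gamma$.

(i) For $n=2$, convexity and (P1) give $R(h)r(h)\le N|S_h(z)|\le Nh$. By
\eqref{inner}, $R(h)\le Nh^\mu$, and therefore
\[
R(h)^{1+\sigma}/r(h)\le Nh^{\mu(2+\sigma)-1}.
\]
This tends to zero if $\sigma>\sigma_0:=\mu^{-1}-2$. Since $\mu>1/3$, we have
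$\sigma_0<1$.

(ii) Let $z=0$ and $D=\Omega^+\cap B_r$. The function
$\bar f=f_-(0)+(f_+(0)-f_-(0))\chi_D$ has the form \eqref{convex-type}, and
$|f-\bar f|$ is as small as we wish near $0$. Iterating Proposition \ref{round},
we obtain, for each $\epsilon>0$,
\[
R(h)\le N_\epsilon h^{\frac12-\epsilon},\qquad
r(h)\ge h^{\frac12+\epsilon}/N_\epsilon .
\]
Then \eqref{ecc} holds if $\epsilon<\sigma/(4+2\sigma)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{C4}, the optimal map is $\nabla u$, where $u$ is a strictly convex,
locally $C^{1,\theta}$ Alexandrov solution of
$\det D^2u=\rho_0/\rho_1(\nabla u)$ in $\Omega$. This right-hand side is locally
H\"older continuous on each side of $\Gamma$, and its jump has the same sign as
that of $\rho_0$. We apply Theorem \ref{thm-main} in a ball centered at $z$.
\end{proof}

\subsection{Singular solutions}

\begin{proof}[Proof of Theorem \ref{thm-ex}]
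We construct the partial Legendre transform $v(y,t)$ of $u$, where $t=x_2$. Let
$s=1/(1+\sigma)\in(1/2,1)$. Fix $\vartheta_-\in(\frac\pi{2s},\pi)$, so that
$\tan\vartheta_-$ and $\tan s\vartheta_-$ are both negative. Define
$\vartheta_+\in(0,\pi/2)$ by
\[
\tan\vartheta_+\tan s\vartheta_+=\tan\vartheta_-\tan s\vartheta_- ,
\]
and set
\begin{equation}\label{angles}
a_+=1,\qquad a_-=-\frac{\tan\vartheta_+}{\tan\vartheta_-}
=-\frac{\tan s\vartheta_-}{\tan s\vartheta_+}>0 .
\end{equation}
Multiplying the two expressions for $a_-$ gives $a_->1$, because
$\tan\vartheta_+>\tan s\vartheta_+$ and
$|\tan s\vartheta_-|>|\tan\vartheta_-|$.

Let $\zeta_\pm=\pm t+iy/a_\pm$. By the first expression in \eqref{angles}, the
sectors $\Sigma_\pm=\{|\arg\zeta_\pm|<\vartheta_\pm\}$ are complementary, with
common boundary $\{|y|=t\tan\vartheta_+\}$. For constants $b_\pm>0$, define
\[
v=-\frac{b_\pm}{1+s}\operatorname{Re}\zeta_\pm^{1+s}\quad\text{in }\Sigma_\pm .
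\]
In $\Sigma_\pm$ we have $v_{tt}+a_\pm^2v_{yy}=0$, and
\[
v_y=\frac{b_\pm}{a_\pm}\operatorname{Im}\zeta_\pm^s,\qquad
v_t=\mp b_\pm\operatorname{Re}\zeta_\pm^s,\qquad
v_{yy}=\frac{s\,b_\pm}{a_\pm^2}\operatorname{Re}\zeta_\pm^{s-1}>0 .
\]
The last inequality holds because $(1-s)\pi<\pi/2$. On the boundary ray with
$y>0$, both limits of $v_y$ are positive. The two limits of $v_t/v_y$ are
$\mp a_\pm\cot s\vartheta_\pm$, and these agree by the second expression in
\eqref{angles}. We can therefore choose $b_\pm$ so that $\nabla v$ is continuous
across this ray, and by evenness across the other one. By Euler's identity, $v$
is continuous as well.

Thus $v\in C^1(\R^2)$ is concave in $t$ and strictly convex in $y$, and
$v_y(\cdot,t)$ maps onto $\R$. Define
\[
u(x_1,t)=\sup_y\big(x_1y-v(y,t)\big).
\]
This function is convex and $C^1$, and locally $C^{1,1}$ outside the origin. At
$x_1=v_y$ it satisfies $\det D^2u=-v_{tt}/v_{yy}=a_\pm^2$. So it is an Alexandrov
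solution with $f_\pm=a_\pm^2$, and it is strictly convex since $n=2$. As $v_y$ is
odd in $y$ and homogeneous of degree $s$, the sector $\Sigma_+$ corresponds to
$\{x_2>c|x_1|^{1/s}\}$ for some $c>0$. Finally,
$u(0,t)=-v(0,t)=b_\pm|t|^{1+s}/(1+s)$ for $\pm t>0$.
\end{proof}

\begin{remark}
Two smooth interfaces which touch can also create a singularity. In the above
construction, take
\[
v=\begin{cases}
-\frac23\operatorname{Re}\,(|t|+iy)^{3/2},&|y|\le\sqrt3\,|t|,\\[2pt]
\frac23\,3^{-3/4}\operatorname{Re}\,(|y|+3it)^{3/2},&|y|\ge\sqrt3\,|t|.
\end{cases}
\]
On the ray $y=\sqrt3\,t>0$, both formulas give
$(v_y,v_t)=\sqrt{t/2}\,(1,-\sqrt3)$. The resulting $u$ solves $\det D^2u=1$ in
$\{|x_2|>2x_1^2\}$ and $\det D^2u=9$ elsewhere, and
$u(0,x_2)=\frac23|x_2|^{3/2}$. This example has the same type of homogeneity as
those in \cite{W}. It shows that the estimates of \cite{LV} for touching
inclusions have no analogue for \eqref{main} at large contrast.
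\end{remark}

\begin{remark}
Adding $\frac12(x_3^2+\dots+x_n^2)$ extends both examples to every dimension. In
particular, in Theorem \ref{thm-main}(ii) it matters that the convex side carries
the larger value of $f$. For $n\ge3$, we do not know whether Theorem
\ref{thm-main} holds for all $C^{1,1}$ interfaces, as \eqref{inner} is then too
weak to imply \eqref{ecc}. We also do not claim that the exponent $\beta$ is
optimal.
\end{remark}

\end{document}
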